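\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate,booktabs}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage{hyperref}

\declaretheorem{theorem}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem]{corollary}
\declaretheorem[sibling=theorem,style=definition]{definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Tight Approximation Bounds for Streaming Matching Size\\
on Forests and Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well the size of a maximum matching can be estimated in one pass
over an adversarially ordered stream of edges.
On forests, we give a $(7/4+\eps)$-approximation in $O(\log^2 n)$ bits,
improving the previous factor $2+\eps$.
We prove that every factor below $7/4$ requires $\Omega(\sqrt n)$ bits, even on
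forests of maximum degree four. The previous lower bound applied to factors
below $3/2$.
On graphs of any fixed arboricity $\alpha$, we give a $(2+\eps)$-approximation
in $O(\log^2 n)$ bits, improving the previous factor $\alpha+2+\eps$.
No constant below $2$ works for all $\alpha$: every such factor requires
$\Omega(\sqrt n)$ bits on bipartite graphs of bounded degree.
Both the algorithms and the lower bounds come from online matching, with the
direction of time reversed.
\end{abstract}

\section{Introduction}\label{sec:intro}

We consider the estimation of matching size in the streaming model.
The edges of a graph on $n$ known vertices are presented once, in an order
chosen by an adversary. The memory of the algorithm is far too small to hold a
matching, so it is only asked for a number that is within a given factor of the
maximum matching size. The question is which factors can be achieved with
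polylogarithmic memory.

Esfandiari, Hajiaghayi, Liaghat, Monemizadeh and Onak~\cite{EHLMO} began the
study of this question for sparse graphs. They obtained the factor $2+\eps$ on
trees, and showed that any factor below $3/2$ needs $\Omega(\sqrt n)$ bits,
already on disjoint unions of short paths.
Bury and Schwiegelshohn~\cite{BS} achieved $2+\eps$ on trees in polylogarithmic
space. For graphs of arboricity $\alpha$, the best factor known in
polylogarithmic space is $\alpha+2+\eps$, due to McGregor and
Vorotnikova~\cite{MV}. This is $5+\eps$ for planar graphs.
To our knowledge, neither the gap between $3/2$ and $2$ for forests nor the gap
between $3/2$ and $\alpha+2$ has been narrowed.
We show that the answer for forests is $7/4$, and that the best factor valid for
all classes of bounded arboricity is $2$.

Our starting point is the recent work of Bosek, Gutowski, Putra and
Zych-Pawlewicz~\cite{BGPZ} on a different problem, online matching under edge
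arrivals. They tie the weight of each vertex in a fractional cover to its load in
a fractional matching through a \emph{cover function}. This gives a
$4/7$-competitive algorithm on forests, in which the weight of an edge depends
only on the current loads of its two endpoints.

A streaming algorithm cannot store these loads. It can, however, sample an edge
and watch everything that arrives near it \emph{afterwards}. That is the
information an online algorithm would use if it read the stream
\emph{backwards}. We therefore estimate the value of the online algorithm on the
reversed stream. The obstacle is that the weight of one edge may depend on an
arbitrarily long chain of other edges. We show that the update rule of any cover
function is nonexpansive in the $\ell_1$ norm. This lets us compute nearly
consistent loads from neighborhoods of constant size, and the analysis
of~\cite{BGPZ} turns out to tolerate the remaining inconsistency.

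The correspondence also works for lower bounds. The hardness proof
of~\cite{BGPZ} assigns values to the stages of a construction and weights to its
vertices. We turn any such assignment into two random graphs, one with a large
matching and one with a small vertex cover, which cannot be told apart with
$o(\sqrt n)$ bits.

\paragraph{Our results.}
The following statements concern randomized one-pass algorithms for
insertion-only streams.

\begin{restatable}{theorem}{thmforest}\label{thm:forest}
For every fixed $\eps>0$, there is a $(7/4+\eps)$-approximation for matching size
on forests that uses $O(\log^2 n)$ bits.
\end{restatable}

\begin{restatable}{theorem}{thmsparse}\label{thm:sparse}
For every fixed $\alpha$ and $\eps>0$, there is a $(2+\eps)$-approximation for
matching size on graphs of arboricity at most $\alpha$ that uses $O(\log^2 n)$
bits.
\end{restatable}

\begin{restatable}{theorem}{thmhardforest}\label{thm:hardforest}
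For every fixed $\rho<7/4$, every $\rho$-approximation for matching size on
forests of maximum degree four uses $\Omega(\sqrt n)$ bits.
\end{restatable}

\begin{restatable}{theorem}{thmhardsparse}\label{thm:hardsparse}
For every fixed even $d\geq2$ and $\rho<2-\frac{2}{d+2}$, every
$\rho$-approximation for matching size on bipartite graphs of maximum degree $d$
uses $\Omega(\sqrt n)$ bits.
\end{restatable}

The constant hidden in Theorems~\ref{thm:forest} and~\ref{thm:sparse} is
$\exp(\mathrm{poly}(\alpha/\eps))$, much larger than the one in~\cite{MV}.
We do not determine the best factor for an individual $\alpha\geq2$. For planar
graphs, our results place it between $7/4$ and $2$.

\paragraph{Outline.}
We review earlier work in Section~\ref{sec:related} and fix the model in
Section~\ref{sec:prelim}. In Section~\ref{sec:estimator} we construct a local
estimator, and in Section~\ref{sec:algorithm} we evaluate it on a stream.
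The lower bounds are in Section~\ref{sec:hardness}.

\section{Related work}\label{sec:related}

For arboricity $\alpha$, Esfandiari et al.~\cite{EHLMO} gave an
$O(\alpha)$-approximation in $\widetilde O(\alpha n^{2/3})$ space.
Cormode, Jowhari, Monemizadeh and Muthukrishnan~\cite{CJMM} reached
polylogarithmic space by counting the edges that are followed by few adjacent
edges. McGregor and Vorotnikova~\cite{MV} sharpened this method to the factor
$\alpha+2+\eps$. We sample the same kind of edges, in the same way, but we give
each of them a weight. The fact that these edges nearly preserve the matching size
is a case of the sparsifier of Solomon~\cite{Solomon}.

Better factors were known with additional resources or assumptions.
Chen, Chitnis, Eades and Wirth~\cite{CCEW} obtain $3/2+\eps$ on forests with two
passes and $\widetilde O(\sqrt n)$ space. Jowhari~\cite{Jowhari} obtains
$3.5+\eps$ on planar graphs with $\widetilde O(\sqrt n)$ space under vertex
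arrivals. Local algorithms on graphs of bounded degree have been simulated on
randomly ordered streams~\cite{MMPS}, and on adversarial streams with
$n^{1-\Omega(1)}$ space~\cite{SSSV}. If edges may also be deleted, then
Theorem~\ref{thm:sparse} fails: Assadi, Khanna and Li~\cite{AKL} show that a
$\rho$-approximation then needs polynomial space on graphs of arboricity
$O(\rho)$.

The $3/2$ lower bound of~\cite{EHLMO} is a reduction from Boolean Hidden
Matching, whose one-way communication complexity was determined by Gavinsky,
Kempe, Kerenidis, Raz and de Wolf~\cite{GKKRW}; see also Verbin and
Yu~\cite{VY}. We use their Fourier argument, inside a hybrid argument of the kind
used for Max-Cut by Kapralov, Khanna and Sudan~\cite{KKS}. The principle that
small space cannot separate distributions with equal marginals is central to the
work of Chou, Golovnev, Sudan and Velusamy~\cite{CGSV} on constraint satisfaction.

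For online matching under edge arrivals, Buchbinder, Segev and Tkach~\cite{BST}
obtained the ratio $5/9$ on forests, and Bosek et al.~\cite{BGPZ} proved that
$4/7$ is optimal. Gamlath, Kapralov, Maggiori, Svensson and Wajc~\cite{GKMSW}
proved that $1/2$ is optimal on bipartite graphs. We reuse the hard instances of
the last two papers. Hard online instances have been carried over to streaming
before, for the task of \emph{finding} a matching in near-linear
space~\cite{Kapralov}. Assadi, Jiang and Xiang~\cite{AJX} recently proved that
the factor $2$ is optimal for that task. Such bounds do not apply to algorithms
that only output a number.

\section{Preliminaries}\label{sec:prelim}

All graphs are simple, and $\nu(G)$ is the size of a maximum matching of $G$.
A \emph{fractional vertex cover} assigns weights $y_v\geq0$ to the vertices so
that $y_u+y_v\geq1$ for every edge $uv$. Its total weight is at least $\nu(G)$.
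A graph has \emph{arboricity} at most $\alpha$ if it is a union of $\alpha$
forests. In such a graph, every vertex set $W$ spans at most $\alpha|W|$ edges.
We write $[k]=\{1,\dots,k\}$ and $t^+=\max\{t,0\}$, and logarithms denoted by
$\log$ are binary.

A \emph{stream} lists each edge of a graph $G$ on $[n]$ exactly once. The graph
and the order are fixed before the algorithm makes its random choices.
A \emph{$\rho$-approximation} on a class of graphs reads the stream once and, for
every graph in the class and every order, outputs $Z$ with
\[
\Pr\bigl[\nu(G)/\rho\leq Z\leq\nu(G)\bigr]\geq\tfrac23 .
\]
Space is measured in bits, in the worst case. Our lower bounds hold even if the
algorithm has free access to an unlimited random string.

We use one result from Fourier analysis. For
$\phi\colon\{0,1\}^k\to\mathbb R$ and $S\subseteq[k]$, let
$\widehat\phi(S)=\E_\xi\bigl[\phi(\xi)(-1)^{\sum_{i\in S}\xi_i}\bigr]$.
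If $\phi$ takes values in $\{-1,0,1\}$ and is nonzero on a fraction $\gamma$ of
the cube, then the Bonami--Beckner inequality~\cite[Chapter~9]{ODonnell} gives
\begin{equation}\label{eq:hyper}
\sum_S\theta^{|S|}\,\widehat\phi(S)^2\leq\gamma^{2/(1+\theta)}
\qquad\text{for all }\theta\in[0,1].
\end{equation}

\section{A local estimator}\label{sec:estimator}

The goal of this section is to assign weights to the edges so that their sum
approximates $\nu(G)$ and each weight is determined by a constant number of later
edges. Lemmas~\ref{lem:pay} and~\ref{lem:nonexp} describe a single step of the
online algorithm. Lemma~\ref{lem:fresh} reduces the degrees.
Lemma~\ref{lem:robust} shows that nearly consistent loads give a good estimate,
and Lemma~\ref{lem:iterate} constructs such loads.

\subsection{Cover functions}

Following~\cite{BGPZ}, a \emph{cover function} is a continuous nondecreasing map
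$\psi\colon[0,1]\to[0,1]$ with $\psi(0)=0$ and $\psi(1)=1$. An edge whose
endpoints have loads $a,b\in[0,1]$ receives the weight
\[
\chi(a,b)=\min\bigl\{x\in[0,1-\max\{a,b\}]:\ \psi(a+x)+\psi(b+x)\geq1\bigr\},
\]
and both loads grow by this amount. The minimum exists because the set is closed
and contains $1-\max\{a,b\}$. By continuity and minimality, the sum of the two
values of $\psi$ grows by exactly
\[
\Delta(a,b)=\bigl(1-\psi(a)-\psi(b)\bigr)^+ .
\]
We work with two cover functions, each with a ratio $c$ and a surplus $s$.
\begin{itemize}
\item The \emph{linear rule} has $\psi(m)=m$, $c=\frac12$ and $s=0$.
Here $\chi(a,b)=\frac12(1-a-b)^+$.
\item The \emph{forest rule} of~\cite{BGPZ} has $c=\frac47$, $s=\frac1{14}$ and
\[
\psi(m)=\max\Bigl\{0,\ \frac{7m-1}{8},\ \frac{14m-3}{12},\ \frac{7m-3}{4}\Bigr\}.
\]
Its breakpoints are $\frac17$, $\frac37$ and $\frac67$.
\end{itemize}
In both cases $\psi$ is $(1/c)$-Lipschitz. The next lemma restates the payment
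bounds of~\cite[Section~4]{BGPZ}. We repeat their argument because we need it for
arbitrary loads.

\begin{lemma}\label{lem:pay}
For either rule, if exactly $z$ of the two loads $a,b\in[0,1]$ are zero, then
\[
\chi(a,b)\geq c\,\Delta(a,b)+s\,(z-1).
\]
\end{lemma}
\begin{proof}
For the linear rule, equality holds. Consider the forest rule and let $a\geq b$.
If $\psi(a)+\psi(b)\geq1$, then $\chi=\Delta=0$ and $z\leq1$, so we may assume
that $\psi(a)+\psi(b)<1$. Put
\[
\mu(d)=\min\Bigl\{\frac9{14}-\frac d2,\ \frac57-\frac{2d}3,\ 1-d\Bigr\}
\qquad(0\leq d\leq1).
\]
Substitution on the intervals $[0,\frac37]$, $[\frac37,\frac67]$ and
$[\frac67,1]$ gives $\psi(\mu(d))+\psi(\mu(d)+d)=1$. The load $\mu(d)+d$ is at
least $\frac9{14}$, where $\psi$ is strictly increasing. Hence
$\chi(a,b)=\mu(a-b)-b$. Comparing the linear pieces also gives
$c\,(1-\psi(m))=\min\{c,\mu(m)\}\leq\mu(m)$.

If $z=2$, then $\chi=\mu(0)=c+s$. If $z=1$, then $\chi=\mu(a)\geq c\Delta$.
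For $z=0$, we use that all slopes of $\mu$ are at most $-\frac12$:
\[
c\,(\Delta+1)\leq\mu(a)+\mu(b)
\leq\Bigl(\mu(a-b)-\frac b2\Bigr)+\Bigl(\mu(0)-\frac b2\Bigr)=\chi+c+s .
\qedhere
\]
\end{proof}

The second property says that one step never amplifies an error in the loads.

\begin{lemma}\label{lem:nonexp}
For every cover function, the map
$(a,b)\mapsto\bigl(a+\chi(a,b),\,b+\chi(a,b)\bigr)$ is nonexpansive in the
$\ell_1$ norm.
\end{lemma}
\begin{proof}
Let $x=\chi(a,b)$ and $x'=\chi(a',b')$, and assume by symmetry that
$t=x'-x\geq0$. With $p=a'-a$ and $q=b'-b$, we must show that
$|p+t|+|q+t|\leq|p|+|q|$. This is clear for $t=0$, so let $t>0$.

Suppose that $p+t>0$ and $q+t>0$. Then $a'+x'>a+x$, $b'+x'>b+x$ and $x'>0$.
As $\psi$ is nondecreasing, a slightly smaller value than $x'$ would be feasible
in the definition of $\chi(a',b')$, a contradiction. Thus one of the two numbers,
say $p+t$, is at most zero. Then $|p+t|=|p|-t$, while $|q+t|\leq|q|+t$.
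\end{proof}

\subsection{Fresh edges}

Let $G$ have arboricity at most $\alpha$, and fix an integer $D\geq4\alpha$.
At any point of the stream, an edge that has arrived is \emph{fresh} if, at each
of its endpoints, fewer than $D$ edges have arrived after it. Otherwise it is
\emph{stale}, and it stays stale from then on. Let $K$ be the set of edges that
are fresh at the end. We also regard $K$ as a graph.

\begin{lemma}[cf.~\cite{CJMM,Solomon}]\label{lem:fresh}
At all times, the fresh edges form a graph of maximum degree at most $D$ with at
most $2D\nu(G)$ edges. Moreover, $\nu(K)\geq(1-4\alpha/D)\,\nu(G)$.
\end{lemma}
\begin{proof}
Only the last $D$ edges at a vertex can be fresh. The endpoints of a maximum
matching of $G$ cover all edges, which gives the bound $2D\nu(G)$.

Let $U$ be the set of vertices of degree greater than $D$ in $G$. Take a maximum
matching of $G$ and let $M$ consist of its edges that avoid $U$. Then
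$M\subseteq K$ and $\nu(G)\leq|M|+|U|$. Put $W=U\cup V(M)$, and let each vertex
of $U$ mark its last $D$ edges. At most $2\alpha|W|$ marks fall on edges inside
$W$. The other marks fall on distinct edges from $U$ to the complement of $W$,
and all these edges belong to $K$. They form a bipartite graph of maximum degree
at most $D$ with at least $D|U|-2\alpha|W|$ edges. By K\H{o}nig's edge-coloring
theorem, it has a matching of size at least $|U|-2\alpha|W|/D$. Adding $M$ gives
\[
\nu(K)\geq|U|+|M|-\frac{2\alpha}{D}\bigl(|U|+2|M|\bigr)
\geq\Bigl(1-\frac{4\alpha}D\Bigr)\bigl(|U|+|M|\bigr).\qedhere
\]
\end{proof}

\subsection{Nearly consistent loads}

A \emph{port} is a pair $(e,u)$ with $e\in K$ and $u\in e$. Its \emph{successor}
is the port $(f,u)$, where $f$ is the first edge of $K$ at $u$ that arrives after
$e$. If there is no such $f$, the port is \emph{final}.
A \emph{load vector} $\mathbf a$ assigns a number $a_{e,u}\in[0,1]$ to every
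port, with $a_{e,u}=0$ at final ports. It determines edge weights and a new load
vector $F(\mathbf a)$ by
\[
x_{e}=\chi(a_{e,u},a_{e,v})\quad\text{for }e=uv,
\qquad
F(\mathbf a)_{e,u}=
\begin{cases}
a_{f,u}+x_f,&\text{if $(e,u)$ has successor $(f,u)$,}\\
0,&\text{if $(e,u)$ is final.}
\end{cases}
\]
The equation $\mathbf a=F(\mathbf a)$ says that $\mathbf a$ lists the loads seen
by the online algorithm when it processes $K$ in reverse order. We call
$\|\mathbf a-F(\mathbf a)\|_1$ the \emph{residual} of $\mathbf a$. A vector with a
small residual need not be close to the fixed point, but it gives nearly the same
guarantee.

\begin{lemma}\label{lem:robust}
Suppose that we use the linear rule, or that $K$ is a forest and we use the forest
rule. Then the weights of every load vector with residual $\eta$ satisfy
\[
c\,\nu(K)-\eta\ \leq\ \sum_{e\in K}x_e\ \leq\ \nu(K)+D\eta .
\]
\end{lemma}
\begin{proof}
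For a vertex $u$, list its edges in $K$ as $f_1,\dots,f_d$, from the latest to the
earliest. Write $a_i=a_{f_i,u}$, $o_i=a_i+x_{f_i}$ and $o_0=0$, and put
$R_u=\sum_{i=1}^d|a_i-o_{i-1}|$. Then $\sum_uR_u=\eta$.

\emph{Lower bound.} Define
\[
y_u=\sum_{i=1}^d\bigl(\psi(o_i)-\psi(a_i)\bigr)+\frac{R_u}{c}.
\]
The terms of the sum are nonnegative and $\psi$ is $(1/c)$-Lipschitz, so
telescoping gives $y_u\geq\psi(o_i)$ for every $i$. By the definition of $\chi$,
the weights $y_u$ form a fractional vertex cover of $K$. Writing
$\Delta_e=\Delta(a_{e,u},a_{e,v})$ for $e=uv$, we get
\[
\nu(K)\leq\sum_uy_u=\sum_{e\in K}\Delta_e+\frac\eta c .
\]
Let $n_K$ be the number of vertices incident to $K$. Each of them has a final
port, whose load is zero. Summing Lemma~\ref{lem:pay} over the edges yields
\[
\sum_{e\in K}x_e\geq c\sum_{e\in K}\Delta_e+s\,(n_K-|K|).
\]
The last term is nonnegative, because either $s=0$ or $K$ is a forest. The lower
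bound follows.

\emph{Upper bound.} Telescoping also gives
\begin{equation}\label{eq:telescope}
\sum_{j<i}x_{f_j}\leq a_i+R_u\quad\text{for every }i,
\qquad\text{and hence}\qquad
\sum_{j\leq d}x_{f_j}\leq1+R_u .
\end{equation}
A forest $K$ has a vertex cover of size $\nu(K)$. Summing the second inequality
over this cover bounds $\sum_ex_e$ by $\nu(K)+\eta$.

For the linear rule, put $x'_e=(x_e-R_u-R_v)^+$ for $e=uv$. If $x'_e>0$, then
$x_e\leq1-a_{e,u}-a_{e,v}$, and the first inequality in~\eqref{eq:telescope} shows
that $x'_e\leq1-\sum_fx'_f$, where $f$ ranges over the later edges of $K$ adjacent
to $e$. Going through $K$ in reverse order, we can therefore give each edge $e$ a
subset of $[0,1]$ of measure $x'_e$, so that adjacent edges get disjoint sets.
The edges whose sets contain a given point form a matching. Integrating over the
point gives $\sum_ex'_e\leq\nu(K)$. Finally,
$\sum_e(x_e-x'_e)\leq D\sum_uR_u=D\eta$.
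\end{proof}

To obtain a small residual, we damp the iteration, a standard device for
nonexpansive maps. For $\delta\in(0,1)$, define
\begin{equation}\label{eq:iteration}
\mathbf a^0=\mathbf 0,\qquad
\mathbf a^{j+1}=(1-\delta)F(\mathbf a^j),\qquad
h=\lceil\delta^{-1}\ln(1/\delta)\rceil .
\end{equation}

\begin{lemma}\label{lem:iterate}
The load vector $\mathbf a^h$ has residual at most $4\delta|K|$.
\end{lemma}
\begin{proof}
The map $F$ first applies the map of Lemma~\ref{lem:nonexp} to the two ports of
each edge. It then moves each resulting value to at most one port, since no two
ports have the same successor. Thus $F$ is nonexpansive in $\ell_1$. There are
$2|K|$ ports, so
\[
\|\mathbf a^{h+1}-\mathbf a^h\|_1
\leq(1-\delta)^h\|\mathbf a^1-\mathbf a^0\|_1\leq2\delta|K| .
\]
Also $\|F(\mathbf a^h)-\mathbf a^{h+1}\|_1=\delta\|F(\mathbf a^h)\|_1\leq2\delta|K|$.
Add the two bounds.
\end{proof}

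From now on, fix $0<\eps\leq\frac1{10}$ and set $D=\lceil4\alpha/\eps\rceil$ and
$\delta=1/\lceil8D^2/\eps\rceil$. Let $x_e$ denote the weights of $\mathbf a^h$,
and let $X=\sum_{e\in K}x_e$.

\begin{corollary}\label{cor:estimate}
With the linear rule, or with the forest rule when $G$ is a forest,
\[
(c-2\eps)\,\nu(G)\leq X\leq(1+\eps)\,\nu(G).
\]
\end{corollary}
\begin{proof}
By Lemmas~\ref{lem:fresh} and~\ref{lem:iterate}, we have
$(1-\eps)\nu(G)\leq\nu(K)\leq\nu(G)$, and the residual is at most
$8\delta D\nu(G)\leq\eps\nu(G)/D$. Apply Lemma~\ref{lem:robust}.
\end{proof}

\section{Streaming algorithm}\label{sec:algorithm}

It remains to estimate $X$ in one pass. We first show how to follow a single edge
and compute its weight, and then we sample the edges to follow.

\begin{definition}
At any point of the stream, the \emph{$j$-record} of an edge $e$ is defined as
follows. If $e$ is stale, the record consists of $e$ and a flag. If $e$ is fresh,
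it consists of $e$ and, for each endpoint, the number of later edges at that
endpoint. If $e$ is fresh and $j\geq1$, it also contains the $(j-1)$-records of
these later edges, in order of arrival.
\end{definition}

\begin{lemma}\label{lem:record}
The $h$-record of an edge can be maintained from its arrival onwards in
$O((2D)^{h+1}\log n)$ bits. For $e\in K$, the final $h$-record determines $x_e$.
\end{lemma}
\begin{proof}
A record is a tree of depth at most $h$ in which each node has fewer than $2D$
children. When an edge $g$ arrives, visit every existing fresh node whose edge
shares an endpoint with $g$, and increment the counter of that endpoint. If the
counter reaches $D$, flag the node as stale and delete its descendants. Otherwise,
if the node has depth less than $h$, give it a new child for $g$, with both
counters zero. Stale edges never become fresh, so this maintains the record.

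We show by induction on $j$ that the final $j$-record of $e\in K$ determines
$\mathbf a^j$ at both ports of $e$. For $j=0$ these loads are zero. For $j\geq1$,
the record lists all later edges at an endpoint $u$ and tells which of them are in
$K$. It thus identifies the successor $(f,u)$ of $(e,u)$, if there is one. It also
contains the $(j-1)$-record of $f$, which determines $\mathbf a^{j-1}$ at both
ports of $f$. By~\eqref{eq:iteration}, these two loads determine $a^j_{e,u}$.
\end{proof}

Algorithm~\ref{alg:main} uses the sampling scheme of~\cite{CJMM,MV}, with capacity
$k=\lceil1000D^2/\eps^2+2\log n\rceil$. Every edge independently draws a
\emph{level} in $\{0,\dots,\lceil\log n\rceil\}$, which is at least $\ell$ with
probability $2^{-\ell}$ for each $\ell$ in this range.

\begin{algorithm}[ht]
\caption{Estimating the matching size}\label{alg:main}
\KwIn{A stream of edges, a rule, and the parameters $\alpha$ and $\eps$}
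\KwOut{An estimate of $\nu(G)$}
$\ell\gets0$, $Q\gets\emptyset$\;
\ForEach{arriving edge $g$}{
  Update the $h$-records of the edges in $Q$, and remove the stale edges from $Q$\;
  Draw the level of $g$. If it is at least $\ell$, add $g$ to $Q$ and start its
  $h$-record\;
  \While{$|Q|>k$}{
    $\ell\gets\ell+1$, and remove from $Q$ the edges of level less than $\ell$\;
  }
}
Compute $x_e$ for each $e\in Q$ from its record\;
\Return $2^\ell\sum_{e\in Q}x_e\,/\,(1+2\eps)$\;
\end{algorithm}

\begin{lemma}\label{lem:sampling}
With probability at least $2/3$, Algorithm~\ref{alg:main} ends with
$\bigl|2^\ell\sum_{e\in Q}x_e-X\bigr|\leq\eps\nu(G)$.
\end{lemma}
\begin{proof}
Write $\nu=\nu(G)$ and assume $\nu\geq1$. After each arrival, $Q$ is the set of
fresh edges of level at least $\ell$. Let $\ell^*$ be the least nonnegative
integer with $2^{\ell^*}\geq12D\nu/k$, and note that
$\ell^*\leq\lceil\log n\rceil$.

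At a fixed time, the expected number of fresh edges of level at least $\ell^*$ is
at most $k/6$, by Lemma~\ref{lem:fresh}. By the Chernoff bound, this number
exceeds $k$ with probability at most $2^{-k}$. Hence the final $\ell$ is at most
$\ell^*$, except with probability $n^22^{-k}<\frac1{10}$.

For a fixed $i\leq\ell^*$, let $Z_i$ be $2^i$ times the total weight of the edges
of $K$ with level at least $i$. The weights do not depend on the levels. Thus
$Z_0=X$, $\E[Z_i]=X$ and $\operatorname{Var}Z_i\leq2^i|K|\leq2^{i+1}D\nu$.
If $\ell^*\geq1$, then $2^{\ell^*}<24D\nu/k$, and Chebyshev's inequality gives
\[
\sum_{i=1}^{\ell^*}\Pr\bigl[|Z_i-X|>\eps\nu\bigr]
\leq\frac{2^{\ell^*+2}D\nu}{\eps^2\nu^2}
\leq\frac{96D^2}{k\eps^2}<\frac1{10}.
\]
Outside these two failure events, the final value $Z_\ell$ is within $\eps\nu$ of
$X$.
\end{proof}

Both upper bounds now follow.
\thmforest*
\thmsparse*
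\begin{proof}[Proof of Theorems~\ref{thm:forest} and~\ref{thm:sparse}]
Run Algorithm~\ref{alg:main} with the forest rule and $\alpha=1$ in the first
case, and with the linear rule in the second. By Corollary~\ref{cor:estimate} and
Lemma~\ref{lem:sampling}, with probability at least $2/3$ the output lies between
$\frac{c-3\eps}{1+2\eps}\,\nu(G)$ and $\nu(G)$. The factor is $1/c+O(\eps)$, and
we rescale $\eps$.

The algorithm stores at most $k+1=O(\log n)$ records of $O(\log n)$ bits each.
Both rules are piecewise linear with rational coefficients, so the weights are
rationals whose size depends only on $\alpha$ and $\eps$.
\end{proof}

\section{Hardness for streaming matching size}\label{sec:hardness}

The lower bounds are built from the following finite objects. They are the
certificates behind the online hardness proofs in~\cite{BGPZ,GKMSW}, scaled to
integers.

\begin{definition}
A \emph{template} is a graph $H$ with at least one edge, positive integer edge
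values $b_e$, and nonnegative integer vertex weights $y_v$, such that
$y_u+y_v\geq b_{uv}$ for every edge $uv$. Let $H_r$ be the subgraph formed by the
edges of value at least $r$. The \emph{gap} of the template is $P/Y$, where
\[
P=\sum_{r\geq1}\nu(H_r)\qquad\text{and}\qquad Y=\sum_vy_v .
\]
\end{definition}

We show that approximating within a factor smaller than the gap requires
$\Omega(\sqrt n)$ bits, and then we exhibit two families of templates.

\subsection{From a template to a stream}

Number the edges of $H$ as $e_1,\dots,e_m$ so that their values satisfy
$b_1\leq\dots\leq b_m=q$, and orient each edge arbitrarily. Let
$N=\lfloor n/(q|V(H)|)\rfloor$. For every $v\in V(H)$ and $i\in[N]$, create a
\emph{group} $(v,i)$ of $q$ vertices. The remaining vertices stay isolated. In each
group, independently, assign the \emph{ranks} $1,\dots,q$ to the vertices by a
uniformly random bijection.

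The stream consists of phases $1,\dots,m$. Phase $t$, for the edge $e_t=uv$, is
specified by a \emph{twist} $\sigma=(\sigma_1,\dots,\sigma_{N-1})$, which is a
sequence of permutations of $[b_t]$. Draw a new uniformly random permutation $\pi$
of $[N]$. For every $j\in[N-1]$ and $r\in[b_t]$, join the vertex of rank $r$ in
group $(u,\pi(j))$ to the vertex of rank $\sigma_j(r)$ in group $(v,j)$. Present
these edges in lexicographic order of the vertex names. We call the phase
\begin{itemize}
\item \emph{straight} if $\sigma_j(r)=r$ for all $j$ and $r$,
\item \emph{crossed} if $\sigma_j(r)=b_t+1-r$ for all $j$ and $r$, and
\item \emph{neutral} if the $\sigma_j$ are drawn independently and uniformly.
\end{itemize}
A neutral phase joins the vertices of rank at most $b_t$ in two groups by a
uniformly random bijection. To sample it, one only needs to know \emph{which}
vertices have rank at most $b_t$.

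\begin{lemma}\label{lem:gap}
For all twists, the resulting graph $G$ has maximum degree at most that of $H$.
If $H$ is bipartite or a forest, then so is $G$. If all phases are straight, then
$\nu(G)\geq(N-1)P$. If all phases are crossed, then $\nu(G)\leq NY$.
\end{lemma}
\begin{proof}
Each phase is a matching. Hence the projection onto $H$ maps the edges at any
vertex of $G$ to distinct edges of $H$. This gives the claims on degree and
bipartiteness. A cycle of $G$ projects to a closed walk that never immediately
reverses an edge, and a forest has no such walk.

If all phases are straight, each edge of $H_r$ yields $N-1$ disjoint edges between
vertices of rank $r$. Doing this for a maximum matching of each $H_r$ gives a
matching of size $(N-1)P$.

If all phases are crossed, select the vertices of rank at most $y_v$ in every
group $(v,i)$. An edge of phase $t$ joins ranks $r$ and $b_t+1-r$ over $u$ and $v$.
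If $r>y_u$, then $b_t+1-r\leq b_t-y_u\leq y_v$. So the selected vertices cover
$G$, and there are at most $NY$ of them.
\end{proof}

\subsection{Twists cannot be detected}

We need a bipartite version of the hidden matching bound of Gavinsky et
al.~\cite{GKKRW}, in which all but one pair are matched. The proof follows theirs.

\begin{lemma}\label{lem:hidden}
Let $\xi,\xi'\in\{0,1\}^N$ and a permutation $\pi$ of $[N]$ be independent and
uniform. Put $w_j=\xi_{\pi(j)}\oplus\xi'_j$ for $j\in[N-1]$. Let $f(\xi,\xi')$ be
a message of $B\geq\log N$ bits, and let $w^*\in\{0,1\}^{N-1}$ be uniform and
independent of everything else. Then the total variation distance between
$(f,\pi,w)$ and $(f,\pi,w^*)$ is at most $6B/\sqrt N$.
\end{lemma}
\begin{proof}
We may assume that $1\leq B\leq\sqrt N/6$. Put $\beta=2B$. The messages of
probability less than $2^{-\beta}$ have total probability at most
$2^{-B}\leq1/N$. Fix any other message. Let $\phi$ be the indicator of its
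preimage in $\{0,1\}^{2N}$, and let $\gamma\geq2^{-\beta}$ be the density of the
preimage. Define
\[
g(S)=\widehat\phi(S)/\gamma
\qquad\text{and}\qquad
W_i=\sum_{|S|=i}g(S)^2 .
\]
Parseval's identity gives $\sum_iW_i=1/\gamma\leq2^\beta$. For $1\leq k\leq\beta$,
inequality~\eqref{eq:hyper} with $\theta=k/\beta$ gives
$\theta^{2k}W_{2k}\leq\gamma^{-2\theta}\leq2^{2k}$, that is,
$W_{2k}\leq(2\beta/k)^{2k}$. The same bound holds for $W_{2N-2k}$, because
multiplying $\phi$ by the parity character of all $2N$ bits replaces each $S$ by
its complement.

Given the message and $\pi$, the bias of $\bigoplus_{j\in J}w_j$ is $g(S_J)$, where
$S_J$ consists of the coordinates $\pi(J)$ of $\xi$ and the coordinates $J$ of
$\xi'$. By Cauchy--Schwarz and Parseval, the distance of $w$ from uniform is at
most $\frac12\bigl(\sum_{J\neq\emptyset}g(S_J)^2\bigr)^{1/2}$. The set $\pi(J)$ is
uniform among the sets of its size, and $|J|\leq N-1$. Therefore
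\begin{align*}
\E_\pi\sum_{J\neq\emptyset}g(S_J)^2
\leq\sum_{k=1}^{N-1}\frac{W_{2k}}{\binom Nk}
&\leq2\sum_{k=1}^{\beta}\Bigl(\frac kN\Bigr)^k\Bigl(\frac{2\beta}k\Bigr)^{2k}
   +\frac{2^\beta}{\binom N\beta}\\
&\leq2\sum_{k\geq1}\Bigl(\frac{4\beta^2}N\Bigr)^k
   +\Bigl(\frac{2\beta}N\Bigr)^\beta
\leq\frac{20\beta^2}N .
\end{align*}
Here the terms with $k\leq\beta$ and $k\geq N-\beta$ were bounded individually,
the others were bounded together, and we used $4\beta^2/N\leq\frac12$. By Jensen's
inequality, the total distance is at most
$1/N+\sqrt{20}\,B/\sqrt N\leq6B/\sqrt N$.
\end{proof}

Consider a streaming algorithm that uses $B\geq\log N$ bits on all the streams
above and finally accepts or rejects. The next lemma allows us to change the twist
of one phase, provided that all later phases are neutral.

\begin{lemma}\label{lem:phase}
Fix $t$ and the twists of phases $1,\dots,t-1$, and let phases $t+1,\dots,m$ be
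neutral. Let $p(\sigma)$ be the acceptance probability when phase $t$ has twist
$\sigma$. Then $|p(\sigma)-p(\sigma')|\leq12q^2B/\sqrt N$ for all
$\sigma,\sigma'$.
\end{lemma}
\begin{proof}
Bubble sort provides a fixed list of at most $q^2$ transpositions such that every
permutation of $[b_t]$ is the product of a sublist. It therefore suffices to prove
the bound $12B/\sqrt N$ when $\sigma'_j=\sigma_j\circ\tau^{z_j}$ for a single
transposition $\tau$ of $[b_t]$ and some $z\in\{0,1\}^{N-1}$.

Let $e_t=uv$. We simulate the algorithm with two players. Alice holds
$(\xi,\xi')$ as in Lemma~\ref{lem:hidden}, and Bob holds $\pi$ and a string
$\bar w\in\{0,1\}^{N-1}$. They share the random bits of the algorithm, the
permutations of the phases before $t$, and uniformly random \emph{provisional}
ranks in all groups. Alice defines the true ranks as follows, for $r\in[b_t]$.
\begin{itemize}
\item In group $(u,i)$, provisional rank $r$ becomes $\tau^{\xi_i}(r)$.
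\item In group $(v,j)$ with $j<N$, provisional rank $\sigma_j(r)$ becomes
$\sigma_j(\tau^{\xi'_j}(r))$.
\end{itemize}
All other ranks are unchanged. The true ranks are uniform, independent across
groups, and independent of $(\xi,\xi',\pi)$. Alice runs the algorithm on phases
$1,\dots,t-1$, built from the true ranks, and sends its memory to Bob.

For phase $t$, Bob joins provisional rank $r$ in group $(u,\pi(j))$ to provisional
rank $\sigma_j(\tau^{\bar w_j}(r))$ in group $(v,j)$. In terms of the true ranks,
he has used the permutation
\[
\sigma_j\circ\tau^{\,\xi_{\pi(j)}\oplus\,\xi'_j\,\oplus\,\bar w_j}.
\]
Alice only permuted ranks within $[b_t]$, and $b_{t'}\geq b_t$ for $t'>t$. So Bob
knows which vertices have true rank at most $b_{t'}$, and he can sample the
remaining neutral phases and finish the run.

Let $w$ be as in Lemma~\ref{lem:hidden}. Bob accepts with probability $p(\sigma)$
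if $\bar w=w$, and with probability $p(\sigma')$ if $\bar w=w\oplus z$. Once the
shared randomness is fixed, the message is a function of $(\xi,\xi')$. By
Lemma~\ref{lem:hidden}, both probabilities are within $6B/\sqrt N$ of the
acceptance probability for a uniform $\bar w$.
\end{proof}

\begin{lemma}\label{lem:template}
Fix a template and a factor $\rho$ smaller than its gap. Every
$\rho$-approximation on a class that contains all the graphs built from this
template uses $\Omega(\sqrt n)$ bits.
\end{lemma}
\begin{proof}
Let $B$ be the larger of the space used and $\lceil\log N\rceil$. Accept when the
output exceeds $NY+1$. For large $N$ we have $(N-1)P/\rho>NY+1$. By
Lemma~\ref{lem:gap}, the acceptance probability is at least $2/3$ when all phases
are straight, and at most $1/3$ when all phases are crossed.

Starting from either stream, make the phases neutral one by one, in the order
$m,m-1,\dots,1$. A neutral phase is a mixture of fixed twists, so
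Lemma~\ref{lem:phase} applies to each step. Both sequences end with the same
distribution. Hence $\frac13\leq2m\cdot12q^2B/\sqrt N$. As $m$ and $q$ are
constants and $N=\Theta(n)$, the claim follows.
\end{proof}

\subsection{Two families of templates}

The first family consists of the trees of Bosek et al.~\cite[Section~6]{BGPZ}.
Fix $L\geq0$ and put $z_\ell=2^{L-\ell}$. Start with one edge, whose endpoints
have weight $z_0$ and form the set $A_0$. For $\ell=1,\dots,L$ and each
$w\in A_{\ell-1}$, attach to $w$ a path $ww'w''$ and a leaf $d_w$. The new
vertices $w'$ and $w''$ have weight $z_\ell$ and are placed in $A_\ell$, while
$d_w$ has weight zero. Finally, attach a leaf $d_w$ of weight zero to each
$w\in A_L$. The value of an edge is the sum of the weights of its endpoints. The
result is a tree $H$ of maximum degree at most four, and $|A_\ell|=2^{\ell+1}$.

\thmhardforest*
\begin{proof}
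Each set $A_\ell$ has total weight $2z_0$, so $Y=(2L+2)z_0$. The edge values, in
decreasing order, are
\[
2z_0>3z_1>2z_1>\dots>3z_L>2z_L>z_L .
\]
We claim that each $H_r$ has a perfect matching on the vertices it touches. For
$r=2z_\ell$, take the edges $wd_w$ for $w\in A_0\cup\dots\cup A_{\ell-1}$, together
with the edges that pair up $A_\ell$. For $r=3z_\ell$, take the edges $wd_w$ for
$w\in A_0\cup\dots\cup A_{\ell-2}$ and the edges $ww'$ for $w\in A_{\ell-1}$. For
$r=z_L$, take all the edges $wd_w$.

Consequently, $2P$ is the sum, over all vertices, of the largest value of an
incident edge. The set $A_0$ contributes $4z_0$. For each $w\in A_{\ell-1}$, the
vertices $w'$, $w''$ and $d_w$ contribute $3z_\ell+2z_\ell+2z_\ell$, which adds up
to $7z_0$ for each $\ell$. The final leaves contribute $2z_0$. Thus
$2P=(7L+6)z_0$, and the gap is
\[
\frac PY=\frac{7L+6}{4L+4}.
\]
This exceeds $\rho$ for a sufficiently large $L$. Apply Lemmas~\ref{lem:gap}
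and~\ref{lem:template}.
\end{proof}

The case $L=0$ recovers the bound $3/2$ of~\cite{EHLMO}. The second family
consists of the graphs of Gamlath et al.~\cite[Section~2]{GKMSW}.

\thmhardsparse*
\begin{proof}
Write $d=2p$. Take vertices $u_1,\dots,u_d$ and $v_1,\dots,v_d$. Whenever
$i+j\leq d+1$, add the edge $u_iv_j$ with value $d+2-i-j$. Give both $u_i$ and
$v_i$ the weight $(p+1-i)^+$. This is a bipartite template of maximum degree $d$,
with $Y=p(p+1)$. For $r\in[d]$, the edges of value exactly $r$ form a matching of
size $d+1-r$, so $P\geq p(2p+1)$. The gap is therefore at least
$\frac{2p+1}{p+1}=2-\frac2{d+2}$. Apply Lemmas~\ref{lem:gap}
and~\ref{lem:template}.
\end{proof}

\paragraph{Connected trees.}
Theorem~\ref{thm:hardforest} also holds on trees, without the degree bound. Root
the template and reserve one vertex as a hub. At the start of the stream, join the
hub to all vertices in the groups of the root and to all vertices outside the
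groups. In the phase of the edge from $v$ to its parent, join the hub to every
vertex in the groups of $v$ that receives no edge in that phase. Each vertex other
than the hub now has exactly one parent, so the graph is a tree. Its matching size
has grown by at most one. The additional edges of a phase are determined by that
phase, so the proofs of Lemmas~\ref{lem:phase} and~\ref{lem:template} are
unchanged.

\paragraph{AI methodology.}
The results and the text of this paper were produced by an AI model. They have not
been refereed or formally verified.

\end{document}
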